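\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bohr}{\mathrm{Bohr}}

\title{Invariant word equations in dense subsets of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a subset of density $\alpha$ of an arbitrary finite group $G$ contains at least $\exp(-C\log^{68}(2/\alpha))|G|^{3}$ solutions to $x_1x_2x_3=y^3$. The corresponding bound holds for every word equation of exponent sum zero in which three variables occur exactly once. The bound previously available, from the removal lemma, was of tower type, and ours is best possible apart from the value of the exponent. Moreover, we show that the popular values of such a word include a Bohr set of polylogarithmic rank in a subgroup of quasi-polynomial index.
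\end{abstract}
\maketitle

\section{Introduction}
Roth's theorem~\cite{roth} implies that a dense set of integers contains a positive proportion of all solutions to
\[x+z=2y,\]
and the same is true for longer linear equations whose coefficients add up to zero. We now know that for a set of density $\alpha$ this proportion is quasi-polynomial in $\alpha$. Bounds of this shape first appeared for longer equations, in the work of Schoen and Shkredov~\cite{ssh} and of Schoen and Sisask~\cite{ss}, and Kelley and Meka~\cite{km} obtained them for Roth's equation. For four or more variables Ko\'sciuszko~\cite{kos} showed that the proportion is at least $\exp(-C\log^7(2/\alpha))$.

The picture has been very different when the integers are replaced by an arbitrary finite group $G$. Consider the equation
\[x_1^{a_1}x_2^{a_2}\cdots x_k^{a_k}=1,\qquad a_1+\dots+a_k=0,\]
say with exponents coprime to $|G|$. The removal lemma of Kr\'al', Serra and Vena~\cite{ksv} gives a positive proportion of solutions, but even with the bound of Fox~\cite{fox} its reciprocal is a tower of height $O(\log(2/\alpha))$. For $xz=y^2$ Sanders~\cite{sanders} replaced the tower by a double exponential. Quasi-polynomial bounds are known for the \emph{existence} of some patterns, by passing to large abelian or nilpotent substructures; see Schildkraut~\cite{schild} and Sabatini~\cite{sab}. Such substructures carry a vanishing proportion of the solutions, so they do not help with counting.

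In this paper we show that for long equations the quasi-polynomial count holds in every finite group. We call a word $w(x_1,\dots,x_k)$ \emph{invariant} if the exponents of all its letters add up to zero. A variable is \emph{simple} if it occurs exactly once, with exponent $\pm1$.

\begin{theorem}\label{thm:count}
Let $w(x_1,\dots,x_k)$ be an invariant word with at least three simple variables. Let $G$ be a finite group and let $A\subseteq G$ have size $\alpha|G|>0$. Then there are at least
\[\exp(-C_w\log^{68}(2/\alpha))|G|^{k-1}\]
tuples $(x_1,\dots,x_k)\in A^k$ with $w(x_1,\dots,x_k)=1$.
\end{theorem}

This covers $x_1x_2\cdots x_m=y^m$ for every $m\geq3$, where to our knowledge only tower-type bounds were known. It also covers equations such as $x_1y^{-1}x_2y^{-1}x_3=y$, to which the removal lemma does not directly apply. The exponent $68$ has not been optimized. It cannot be taken below $2$ for $x_1x_2x_3=y^3$, even in cyclic groups, by the Behrend-type construction in~\cite[Theorem 4]{kos}. Some assumption on $w$ is needed, as the equation $xy=yx$ shows. Our proof does not cover words with only two simple variables, so it leaves $xz=y^2$ open.

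We deduce Theorem~\ref{thm:count} from the following statement, which is a quantitative non-abelian relative of a theorem of Bergelson and Ruzsa~\cite{br}. Bohr sets in a subgroup are defined in Section~2.

\begin{theorem}\label{thm:bohr}
Let $w$, $G$, $A$ be as in Theorem~\ref{thm:count} and put $L=2+\log(1/\alpha)$. There is a Bohr set $B$ of rank at most $C_wL^{10}$ and radius at least $\exp(-C_wL^{10})$, in a subgroup of index at most $\exp(C_wL^{68})$, such that for every $t\in B$ the equation $w(x_1,\dots,x_k)=t$ has at least $\exp(-C_wL^{68})|G|^{k-1}$ solutions in $A^k$.
\end{theorem}

The proof is a density increment argument with $O(L)$ steps, so the cost of each step has to be \emph{added} to the previous costs. There are two obstacles to this. The first is that Chang's lemma is not available. Quasi-polynomial structure theorems for approximate groups have recently appeared~\cite{ag1,ag2}, but applying a theorem with polynomial losses afresh at each step would compound those losses. We use instead a lemma on monomial representations, which depends on the classification of finite simple groups. It is expensive in the index of the subgroup, but it adds only one character, and the index has no influence on later steps. The second obstacle is that $x_1x_2x_3=y^3$ is not invariant under translations. Near a point $y$ it involves conjugation by powers of $y$, which forces us to intersect several conjugates of the subgroup at every step. We show that all these intersections can be taken along one orbit of one element, so that their number grows only linearly.

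\section{Notation}
The letters $c$ and $C$ denote positive absolute constants, and $C_w$, $c_w$ may also depend on $w$. Their values can change from line to line. For a non-empty set $Y$ we write $\mu_Y=1_Y/|Y|$, and $\mu_Y(X)=|X\cap Y|/|Y|$ is the density of $X$ in $Y$. Representations are complex and unitary. We put $\pi(f)=\sum_x f(x)\pi(x)$ and measure it in the operator norm.

A \emph{system} is a pair $(H,\Gamma)$, where $H\leq G$ and $\Gamma$ is a non-empty set of homomorphisms $H\to\mathbb{R}/\mathbb{Z}$, which we call characters. The Bohr set of rank $|\Gamma|$ and radius $\rho$ is
\[B=\Bohr(H,\Gamma,\rho)=\{h\in H:\|\chi(h)\|\leq\rho\text{ for all }\chi\in\Gamma\},\]
and $B_\kappa$ stands for $\Bohr(H,\Gamma,\kappa\rho)$. Sets of this kind were used in non-abelian Bogolyubov lemmas by Conant~\cite{conant}. In all our statements the radii are at most $1$. The set $B$ is symmetric and is a union of cosets of $[H,H]$, so it is invariant under conjugation in $H$. We call it \emph{regular} if
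\[\bigl||B_{1+\kappa}|-|B|\bigr|\leq100|\Gamma||\kappa||B|\qquad\text{whenever }|\kappa|\leq 1/(100|\Gamma|).\]
The next proposition is obtained by applying~\cite[Section 4.4]{tv} in $H/[H,H]$.

\begin{proposition}\label{prop:bohr}
We have $|B|\geq\rho^{|\Gamma|}|H|$, and $B_\lambda$ is regular for some $\lambda\in[1/2,1]$.
\end{proposition}

If $B$ is regular of rank at most $d$, $\kappa\leq1/(100d)$ and $t\in B_\kappa$, then $tB=Bt\subseteq B_{1+\kappa}$. Hence for every set $X$
\begin{equation}\label{eq:shift}
\|\mu_{tB}-\mu_B\|_1\leq200d\kappa,\qquad|\mu_{tB}(X)-\mu_B(X)|\leq100d\kappa.
\end{equation}

We say that $(H',\Gamma')$ is an \emph{$(s,r)$-refinement} of $(H,\Gamma)$ if $H'\leq H$ has index at most $e^s$, and $\Gamma'$ consists of the restrictions of the members of $\Gamma$ and at most $r$ further characters. We use the same word for Bohr sets of these systems. Members of $\Gamma$ are class functions on $H$, so conjugation by an element of $H$ takes $(s,r)$-refinements to $(s,r)$-refinements. In particular, if $B'$ is one and $a,b\in H$, then $aB'b$ and $(B'b)^{-1}$ are right translates of $(s,r)$-refinements of the same radius, which are regular if $B'$ is.

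Suppose that $B$ has rank at most $d$ and radius $\rho$, and let $D\geq2$. A \emph{refinement of cost $D$} is a regular $(s,r)$-refinement of radius $\rho'$, where
\begin{equation}\label{eq:cost}
r\leq CD,\qquad\rho'\geq\rho(d+D)^{-CD},\qquad s\leq CD\bigl((d+D)\log(2/\rho')\bigr)^3.
\end{equation}
Note that $[G:H]$ does not occur here, and that the bound on $r$ involves neither $d$ nor $\rho$.

\section{Tools for working with representations}
The aim of this section is a substitute for Chang's lemma. We first show that an irreducible representation has an eigenvector for a subgroup of quasi-polynomial index. The analysis of primitive groups that we need goes back to Weisfeiler~\cite{weis} and Collins~\cite{collins}, and was used in related problems by Nikolov and Pyber~\cite{np} and by Green~\cite{green}. The following known facts will be enough.

\begin{theorem}\label{thm:facts}
\begin{enumerate}[(a)]
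\item Let $H\leq\mathrm{GL}_n(\mathbb{C})$ be finite, irreducible and primitive, with centre $Z$, Fitting subgroup $F$ and components $E_1,\dots,E_\ell$. Then $Z$ is a cyclic group of scalars, $F/Z$ is abelian of order at most $n^2$, and the centralizer of $FE_1\cdots E_\ell$ in $H$ is $Z$. Each irreducible constituent for $E_1\cdots E_\ell$ is a tensor product of faithful irreducible representations of the $E_i$.
\item Every finite simple group is generated by two elements. If a quasisimple group $E$ has a faithful irreducible representation of degree $n$, then either $E\cong\mathrm{Alt}(m)$ with $10\leq m\leq n+1$, or $\log|E/Z(E)|\leq C\log^2n$.
\end{enumerate}
\end{theorem}

Part (a) is Clifford theory, see~\cite[Section 2]{collins}. Part (b) uses the classification. For generation see~\cite{agu}. The bound on the order follows from the Landazuri--Seitz estimates~\cite{ls} for groups of Lie type, and from Schur's lower bound $2^{\lfloor m/2\rfloor-1}$ for the degree of a faithful representation of the double cover of $\mathrm{Alt}(m)$. The alternating groups are too large for such a bound, and we treat them directly.

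\begin{lemma}\label{lem:alt}
Let $m\geq10$. A non-trivial irreducible representation of $\mathrm{Alt}(m)$ of degree $n$ has a non-zero vector fixed by a subgroup of index at most $\exp(C\log^2n)$.
\end{lemma}
\begin{proof}
The representation is a constituent of a Specht module $S^\lambda$ of dimension at most $2n$. After transposing $\lambda$ we may assume that its first row is at least as long as its first column. Put $j=m-\lambda_1$.

Let $h$ be the number of antidiagonals that meet the diagram. Filling them one after another, each in any order, produces standard tableaux. Since $a!\geq2^{a-1}$, this gives $\dim S^\lambda\geq2^{m-h}$. Take a cell in row $a$ and column $b$ with $a+b-1=h$. If $a=1$ or $b=1$, then $h\leq\lambda_1$. Otherwise $j\geq(a-1)b\geq2(a-1)$, and $h\leq\lambda_1+j/2$. In both cases $m-h\geq j/2$, so $j\leq2\log_2(2n)$.

By the branching rule the pointwise stabilizer of $j$ points fixes a non-zero vector of $S^\lambda$, and hence of one of its $\mathrm{Alt}(m)$-constituents. The constituents are conjugate under $\mathrm{Sym}(m)$, so the same holds for each of them. This stabilizer has index at most $m^j\leq(n+1)^j$.
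\end{proof}

\begin{lemma}\label{lem:monomial}
Let $\pi$ be an irreducible representation of degree $n$ of a finite group $H$. There is a subgroup $K$ of index at most $\exp(C\log^3(2n))$ such that $\pi|_K$ has a one-dimensional constituent.
\end{lemma}
\begin{proof}
The representation $\pi$ is induced from a primitive representation of a subgroup of index at most $n$. We may therefore assume that $\pi$ is primitive and, after factoring out its kernel, faithful. We may also assume $n\geq2$. We use the notation of Theorem~\ref{thm:facts}. The degrees $n_i\geq2$ of the tensor factors satisfy $\prod n_i\leq n$, so $\ell\leq\log_2n$.

Let $N$ be the product of the components that are alternating groups of degree at least $10$, and let $F_0$ be the product of $F$ and the other components. Both are normal in $H$. The group $F_0/Z$ has order $q\leq\exp(C\log^2n)$ and is generated by at most $4\log_2n$ elements. As $Z$ is cyclic, $|\mathrm{Hom}(F_0/Z,Z)|\leq q$. Thus $F_0$ has at most $q^{4\log_2n+1}$ automorphisms fixing $Z$ pointwise. We also have $|\mathrm{Aut}(N)|\leq2^\ell\ell!\,|N|$. Since $H/Z$ acts faithfully on $NF_0$ by conjugation,
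\[[H:NZ]\leq2^\ell\ell!\,q^{4\log_2n+1}\leq\exp(C\log^3n).\]
Applying Lemma~\ref{lem:alt} to each tensor factor, we find $N_0\leq N$ of index at most $\exp(C\log^2n)$ which fixes a non-zero vector. We take $K=N_0Z$.
\end{proof}

We now turn a large Fourier coefficient of any degree into a density increment. Only one new character is needed.

\begin{lemma}\label{lem:step}
Let $B=\Bohr(H,\Gamma,\rho)$ be regular of rank at most $d$ and let $X\subseteq B$ be non-empty. Suppose that $\|\pi(\mu_X)-\pi(\mu_B)\|>1/4$ for some irreducible representation $\pi$ of $H$. Then there are $h\in H$ and a regular $(s,1)$-refinement $B'$ of $B$ such that
\[\mu_{B'h}(X)\geq1.001\mu_B(X).\]
Moreover, $s\leq C\log^3(2|H|/|X|)$ and the radius of $B'$ is between $c\rho/d$ and $\rho$.
\end{lemma}
\begin{proof}
Let $n$ be the degree of $\pi$. If $n>1$, then $\pi$ has no non-zero vector fixed by $[H,H]$, so $\pi(\mu_B)=0$. As in Gowers's work on quasirandom groups~\cite{gowers}, Plancherel's identity gives $n\|\pi(\mu_X)\|^2\leq|H|/|X|$. In any case, then, $n\leq16|H|/|X|$.

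By Lemma~\ref{lem:monomial} and Frobenius reciprocity there are a subgroup $K$ of the required index and a character $\psi$ of $K$ such that $\pi$ embeds in the space
\[\mathcal{V}=\{v:H\to\mathbb{C}\ :\ v(bx)=e^{2\pi i\psi(b)}v(x)\text{ for all }b\in K,\ x\in H\},\]
on which $H$ acts by right translation. Choose a regular $B^\sharp=\Bohr(K,\Gamma|_K\cup\{\psi\},\kappa\rho)$ with $10^{-5}/(2d)\leq\kappa\leq10^{-5}/d$. Then $\beta=\E_{b\in B^\sharp}e^{2\pi i\psi(b)}$ is real and at least $0.99$. The conjugates $B^x=x^{-1}B^\sharp x$, $x\in H$, are refinements of the required kind and lie in $B_\kappa$. Suppose that none of them gives the increment.

Put $\sigma=\mu_X-\mu_B$. For $v\in\mathcal{V}$ and $x\in H$ we have
\[\beta\sum_t\sigma(t)v(xt)=\E_{b\in B^\sharp}\sum_t\sigma(t)v(bxt)=\sum_u(P_x(u)-Q_x(u))v(xu),\]
where $P_x(u)=\mu_{B^xu}(X)/|X|$ and $Q_x(u)=\mu_{B^xu}(B)/|B|$. These are probability measures supported on $B_{1+\kappa}$, and both are bounded by $M=1.001/|B|$. Since $|B_{1+\kappa}|\leq1.001|B|$,
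\[\|P_x-Q_x\|_1\leq\sum_{u\in B_{1+\kappa}}(2M-P_x(u)-Q_x(u))\leq0.005.\]
By the Cauchy--Schwarz inequality,
\[\beta^2\sum_x\Bigl|\sum_t\sigma(t)v(xt)\Bigr|^2\leq0.005M\sum_{u\in B_{1+\kappa}}\sum_x|v(xu)|^2\leq0.01\|v\|_2^2.\]
Hence $\sigma$ acts on $\mathcal{V}$ with norm less than $1/4$, which is a contradiction.
\end{proof}

Iterating this gives the promised substitute for Chang's lemma.

\begin{lemma}\label{lem:chang}
Let $B$ be regular of rank at most $d$ and let $T\subseteq B$ have density at least $e^{-D}$, where $D\geq2$. There are a refinement $B'=\Bohr(H',\Gamma',\rho')\subseteq B$ of cost $D$ and a probability measure $\nu$ on $TT^{-1}\cap H'$ with the following property. For every representation $\pi$ of $H'$, every $m\geq1$, $\kappa\leq1/(100|\Gamma'|)$ and $b\in B'_\kappa$,
\[\|(\pi(b)-1)\pi(\nu)^m\|\leq\max(2\cdot4^{-m},\,800|\Gamma'|\kappa).\]
\end{lemma}
\begin{proof}
Start with $X=T$. As long as Lemma~\ref{lem:step} applies, replace $B$ by $B'$ and $X$ by $Xh^{-1}\cap B'$. This happens at most $CD$ times. All ranks are therefore at most $d+CD$, and the final radius $\rho'$ satisfies~\eqref{eq:cost}. By Proposition~\ref{prop:bohr}, at each step $X$ has density at least $e^{-D}(\rho')^{d+CD}$ in the current subgroup, which gives the bound on $s$.

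At the end we have $X\subseteq B'$ with $XX^{-1}\subseteq TT^{-1}$ and $\|\pi(\mu_X)-\pi(\mu_{B'})\|\leq1/4$ for all irreducible $\pi$. Let $\nu$ be the distribution of $x_1x_2^{-1}$ for independent uniform $x_1,x_2\in X$, so that $\pi(\nu)=\pi(\mu_X)\pi(\mu_X)^*$. It is enough to check the estimate for irreducible $\pi$. If $\|\pi(\mu_X)\|\leq1/2$, the first bound holds. Otherwise $\|\pi(\mu_{B'})\|>1/4$, so $\pi$ is one-dimensional, and by~\eqref{eq:shift}
\[\tfrac14|\pi(b)-1|\leq|\pi(\mu_{bB'})-\pi(\mu_{B'})|\leq200|\Gamma'|\kappa.\qedhere\]
\end{proof}

\section{Finding almost-periods inside a Bohr set}
The sampling argument of Croot and Sisask~\cite{cs} works in any group. In the abelian case Sanders~\cite{sandersbr} and Schoen and Sisask~\cite{ss} pass from the resulting almost-periods to a Bohr set by convolving many times and applying Chang's lemma. We follow the same plan with Lemma~\ref{lem:chang}.

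\begin{theorem}\label{thm:ap}
Let $U=\Bohr(H,\Gamma,\rho)$ be regular of rank at most $d$, and let $Y\subseteq U$ have density at least $e^{-\ell}$, where $\ell\geq2$. For every $S\subseteq H$ there are $h\in H$ and a refinement $B^*$ of $U$ of cost $\ell^4$ such that
\[\mu_{B^*h}(S)\geq\E_{u,v\in Y}1_S(uv^{-1})-0.001.\]
\end{theorem}
\begin{proof}
Let $\epsilon=0.001$, $q=2\lceil\ell\rceil$, $m=\lceil10\ell\rceil$ and $\kappa=1/(1000dm)$. The set $U^+=U_{1+1/(100d)}$ has size at most $2|U|$. Choose a regular dilate $B$ of $U$ with radius in $[\kappa\rho/2,\kappa\rho]$. Define
\[\phi(x)=\E_{u\in Y}1_S(ux),\qquad F(t)=\E_{v\in Y}\phi(tv^{-1}),\qquad\|f\|_{R}^q=\frac1{|U|}\sum_{x\in R}|f(x)|^q.\]

For a tuple $\mathbf{u}=(u_1,\dots,u_N)$ let $\phi_{\mathbf{u}}(x)=\frac1N\sum_i1_S(u_ix)$. If $\mathbf{u}$ is uniform in $Y^N$, the Marcinkiewicz--Zygmund inequality gives $\E|\phi_{\mathbf{u}}(x)-\phi(x)|^q\leq(Cq/N)^{q/2}$ for every $x$. Thus for some $N\leq C\ell^3$ at least half of the tuples in $Y^N$ satisfy
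\[\|\phi_{\mathbf{u}}-\phi\|_{U^+}\leq\epsilon/(100m).\]
Call these tuples good. If $\mathbf{u}$ is good and $t\in B$, then $\mathbf{u}t\in(U^+)^N$. By the pigeonhole principle there is a tuple $\mathbf{z}$ for which $T=\{t\in B:\mathbf{z}t^{-1}\text{ is good}\}$ has density at least $\frac12(e^{-\ell}/2)^N\geq\exp(-C\ell^4)$ in $B$.

Let $t=t_2t_1^{-1}$ with $t_1,t_2\in T$, and let $R=U_{1+2m\kappa}$. Then $\phi_{\mathbf{z}t_2^{-1}}(tx)=\phi_{\mathbf{z}t_1^{-1}}(x)$, and both $R$ and $tR$ lie in $U^+$. It follows that $\|\phi(t\,\cdot)-\phi\|_R\leq\epsilon/(50m)$. If $\tau$ is a product of $m$ elements of $TT^{-1}$, telescoping gives $\|\phi(\tau\,\cdot)-\phi\|_U\leq\epsilon/50$, and by H\"older's inequality
\begin{equation}\label{eq:period}
|F(\tau)-F(1)|\leq e^{\ell/q}\epsilon/50\leq\epsilon/2.
\end{equation}

Apply Lemma~\ref{lem:chang} to $T\subseteq B$ to obtain $B'$ and $\nu$, and let $\tau$ be a product of $m$ independent samples from $\nu$. Let $\lambda$ be the left regular representation of $H$. For $g\in U_{(2m+1)\kappa}$ we have
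\[F(g)=\langle\lambda(g)\mu_{Y^{-1}},\,\phi1_{U^+}\rangle,\]
and the product of the $\ell^2$ norms of the two vectors is at most $2e^{\ell/2}$. Choose a regular $B''=B'_{\kappa'}$ with $\kappa'$ between $ce^{-\ell}/(2|\Gamma'|)$ and $ce^{-\ell}/|\Gamma'|$. Lemma~\ref{lem:chang}, applied to $\lambda|_{H'}$, shows that for all $b\in B''$
\[|\E_\tau F(b\tau)-\E_\tau F(\tau)|\leq2e^{\ell/2}\max(2\cdot4^{-m},800ce^{-\ell})\leq\epsilon/2.\]
Together with~\eqref{eq:period} this gives
\[\E_{u,v\in Y}\E_\tau\,\mu_{uB''\tau v^{-1}}(S)\geq F(1)-\epsilon.\]
We fix the best $u,v,\tau$ and take $B^*=uB''u^{-1}$ and $h=u\tau v^{-1}$. The factors $\kappa$ and $\kappa'$ are absorbed by the constants in~\eqref{eq:cost}.
\end{proof}

\section{Obtaining a local density increment}
We next count solutions to $x_1x_2=x_3$ in three different sets. The steps that lead up to Theorem~\ref{thm:ap} (a high moment, unbalancing and sifting) are those of Kelley and Meka~\cite{km}, set in Bohr sets as by Bloom and Sisask~\cite{bs}. We phrase them for bipartite graphs, as Kelley, Lovett and Meka~\cite{klm} do, since in that form they do not use commutativity.

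\begin{lemma}\label{lem:km}
Let $0<\alpha\leq1$ and $L=2+\log(1/\alpha)$. Let $B=\Bohr(H,\Gamma,\rho)$ and $W=B_\kappa$ be regular of rank at most $d$, with $\kappa\leq\alpha/(10^5d)$. Suppose that $A_1,A_2\subseteq B$ and $A_3\subseteq W$ have densities at least $\alpha$ in these sets. Then either
\[|\{(x_1,x_2)\in A_1\times A_2:x_1x_2\in A_3\}|\geq\tfrac12\alpha^3|B||W|,\]
or there are $i\in\{1,2\}$, $h\in H$ and a refinement $B^*$ of $W$ of cost $L^8$ such that $\mu_{B^*h}(A_i)\geq1.01\mu_B(A_i)$.
\end{lemma}
\begin{proof}
Let $\alpha_i=\mu_B(A_i)$ for $i=1,2$. For $u,v\in W$ define functions on $B$ by
\[f_u(x)=\alpha_1^{-1}1_{A_1}(ux)-1,\qquad g_v(x)=\alpha_2^{-1}1_{A_2^{-1}}(vx)-1.\]
In this proof $\langle f,g\rangle=\E_{x\in B}f(x)g(x)$. By~\eqref{eq:shift} all $f_u$ and $g_v$ have mean at most $0.001$ in absolute value. Let $r(t)$ be the number of representations $t=x_1x_2$ with $x_i\in A_i$, divided by $\alpha_1\alpha_2|B|$. Since $(ux)(vx)^{-1}=uv^{-1}$,
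\[r(uv^{-1})\geq\langle1+f_u,1+g_v\rangle\geq0.998+\langle f_u,g_v\rangle.\]

Suppose that the first conclusion fails. Then the mean of $r$ on $A_3$ is less than $1/2$, so $r(t)\leq3/4$ for at least $\alpha|W|/3$ elements $t\in W$. Choose a regular $V=W_{\kappa'}$ with $\alpha/(1200d)\leq\kappa'\leq\alpha/(600d)$. At least $\alpha|W|/6$ of those $t$ lie in $W_{1-\kappa'}$. For uniform $u\in W$ and $v\in V$, each of them equals $uv^{-1}$ with probability $1/|W|$. Let $p$ be the least even integer with $p\geq\max(40,\log_2(6/\alpha))$. Then
\[10^{-p}\leq\frac{\alpha}{6}5^{-p}\leq\E_{u\in W,\,v\in V}\langle f_u,g_v\rangle^p=\langle\E_uf_u^{\otimes p},\E_vg_v^{\otimes p}\rangle.\]
By the Cauchy--Schwarz inequality, one of $\E_{u,u'\in W}\langle f_u,f_{u'}\rangle^p$ and $\E_{v,v'\in V}\langle g_v,g_{v'}\rangle^p$ is at least $10^{-p}$. Accordingly let $(X,U)$ be $(A_1,W)$ or $(A_2^{-1},V)$, let $\beta=\mu_B(X)$, and let $Z(u,u')$ be the corresponding inner product, viewed as a random variable on $U\times U$.

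Every moment $\E Z^j$ is the squared norm of an average of tensor powers, so it is non-negative. With $q=20p$ we obtain
\[\E(1+Z)^q\geq\binom qp\E Z^p\geq2^p\geq1.035^q.\]
The function $R(u,u')=\beta^{-2}\E_{x\in B}1_X(ux)1_X(u'x)$ differs from $1+Z$ by at most $0.002$, and so $\E R^q\geq1.03^q$.

Pick $x_1,\dots,x_q\in B$ independently and uniformly, and put
\[Y=\{u\in U:ux_j\in X\text{ for all }j\}.\]
A pair $(u,u')$ lies in $Y\times Y$ with probability $(\beta^2R(u,u'))^q$. Let $Q$ be the number of pairs in $Y\times Y$ with $R<1.02$. As $q\geq800$, we have $(1.02/1.03)^q\leq1/2000$, and
\[\E\bigl(|Y|^2-1000Q\bigr)\geq(1.03^q-1000\cdot1.02^q)\beta^{2q}|U|^2\geq\alpha^{2q}|U|^2.\]
We can therefore fix $Y$ of density at least $\alpha^q\geq\exp(-CL^2)$ in $U$ with $Q\leq|Y|^2/1000$.

Let $S=\{t\in H:|X\cap tX|\geq1.02\beta|X|\}$. If $R(u,u')\geq1.02$, then $uu'^{-1}\in S$. Theorem~\ref{thm:ap} with $\ell=CL^2$ gives a refinement $B^*$ of cost $L^8$ and $h\in H$ with $\mu_{B^*h}(S)\geq0.998$. Hence
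\[\E_{x\in X}\mu_{B^*hx}(X)=\E_{t\in B^*h}\frac{|X\cap tX|}{|X|}\geq0.998\cdot1.02\beta\geq1.01\beta.\]
We choose the best $x$, and take inverses if $X=A_2^{-1}$.
\end{proof}

\section{Controlling the conjugates}
Fix a word $w$ as in Theorem~\ref{thm:count} and write it letter by letter as $\prod_{j=1}^nx_{i(j)}^{\epsilon_j}$ with $\epsilon_j=\pm1$. We may assume that $x_1,x_2,x_3$ are simple and occur in this order. Substitute $x_i=h_iy$ and move the powers of $y$ to the right. They cancel because $w$ is invariant, and we get
\begin{equation}\label{eq:word}
w(h_1y,\dots,h_ky)=\prod_{j=1}^ny^{e_j}h_{i(j)}^{\epsilon_j}y^{-e_j},
\end{equation}
where the integers $e_j\in[-n,n]$ depend only on $w$.

To use Lemma~\ref{lem:km} we need all factors in~\eqref{eq:word} to lie in one Bohr set. Given a system $(H,\Gamma)$, an element $y\in G$ and a finite interval of integers $J$ containing $0$, define
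\[H^y_J=\bigcap_{j\in J}y^jHy^{-j},\qquad\Gamma^y_J=\{h\mapsto\chi(y^{-j}hy^j):\chi\in\Gamma,\ j\in J\},\]
where $\Gamma^y_J$ is a set of characters of $H^y_J$. We write $B^y_J(\rho)=\Bohr(H^y_J,\Gamma^y_J,\rho)$. The map $h\mapsto y^ehy^{-e}$ carries the system for $J$ to the system for $J+e$. From now on all intervals are assumed to contain $0$.

These systems depend on $y$, but the next lemma shows that they are locally constant.

\begin{lemma}\label{lem:constant}
If $y'\in H^y_Jy$, then $(H^{y'}_J,\Gamma^{y'}_J)=(H^y_J,\Gamma^y_J)$.
\end{lemma}
\begin{proof}
Write $y'=ay$, where $a$ fixes the coset $y^jH$ for every $j\in J$. We claim that $y'^jH=y^jH$ for $j\in J$, and use induction on $|j|$. For $j>0$ we have $y'^jH=ay\cdot y^{j-1}H=y^jH$. For $j<0$ we have $y'^jH=y^{-1}a^{-1}y^{j+1}H=y^jH$. Thus the subgroups agree. The characters agree as well, since each $\chi\in\Gamma$ is a class function on $H$.
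\end{proof}

Passing from $H$ to $H^y_J$ may raise the index to the power $|J|$, and we cannot afford this at each of $L$ steps. We therefore keep track of all intervals at once. (For abelian groups with matrix coefficients, Pilatte~\cite{pilatte} has a related count of frequencies.) Let us say that $(H,\Gamma,g)$ has \emph{type} $(s_0,s_1;r_0,r_1)$ if for every $y\in Hg$ and every interval $I$
\[\log[G:H^y_I]\leq s_0+s_1|I|,\qquad|\Gamma^y_I|\leq r_0+r_1|I|.\]

\begin{lemma}\label{lem:type}
Suppose that $(H,\Gamma,g)$ has type $(s_0,s_1;r_0,r_1)$. Let $y\in Hg$, let $(H',\Gamma')$ be an $(s,r)$-refinement of $(H^y_J,\Gamma^y_J)$ and let $g'\in H^y_Jy$. Then $(H',\Gamma',g')$ has type
\[(s_0+s_1|J|,\ s_1+s;\ r_0+r_1|J|,\ r_1+r).\]
\end{lemma}
\begin{proof}
Let $z\in H'g'$. Then $z\in H^y_Jy\subseteq Hg$, and by Lemma~\ref{lem:constant} the system $(H',\Gamma')$ is an $(s,r)$-refinement of $(H^z_J,\Gamma^z_J)$. We have
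\[\bigcap_{i\in I}z^iH^z_Jz^{-i}=H^z_{I+J},\]
and $(H')^z_I$ has index at most $e^{s|I|}$ in this group. Likewise $(\Gamma')^z_I$ consists of restrictions of members of $\Gamma^z_{I+J}$ and at most $r|I|$ other characters. The lemma follows since $|I+J|\leq|I|+|J|$.
\end{proof}

We are ready for the step of the iteration. To choose $y$ we use Bourgain's averaging argument~\cite{bourgain}, which Lemma~\ref{lem:constant} makes available here. Put $I=[-n,n]$ and $I'=[-2n,2n]$.

\begin{lemma}\label{lem:iterate}
Let $B=\Bohr(H,\Gamma,\rho)$ be regular and let $\mu_{Bg}(A)=\alpha_0\geq\alpha$. Suppose that $|\Gamma^y_J|\leq d$ for all $y\in Hg$ and $J\subseteq I'$. Put $L=2+\log(1/\alpha)$, $\kappa=\alpha/(10^6nd)$ and $\rho_0=\kappa^3\rho/8$. Then for some $y\in Bg$ one of the following holds.
\begin{enumerate}[(i)]
\item For every $t\in B^y_I(\rho_0)$ the equation $w=t$ has at least $\frac12(\alpha/2)^k|B^y_{I'}(\rho_0)|^{k-1}$ solutions in $A^k$.
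\item There are an interval $J\subseteq I'$, a refinement $B'$ of $B^y_J(\rho_0)$ of cost $L^8$ and $g'\in H^y_Jy$ such that $\mu_{B'g'}(A)\geq1.001\alpha_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i=1,2,3$ let $y^{a_i}h_i^{\delta_i}y^{-a_i}$ be the factor of~\eqref{eq:word} that contains $h_i$, and put $J_i=I-a_i$. Put $J_4=I'$. For each $y\in Hg$ choose radii
\[\rho_1=\rho_2\in[\kappa\rho/2,\kappa\rho],\qquad\rho_3\in[\kappa^2\rho/4,\kappa^2\rho/2],\qquad\rho_4\in[\kappa^3\rho/8,\kappa^3\rho/4]\]
so that every $B^y_{J_i}(\rho_i)$ is regular. The systems for $I,J_1,J_2,J_3$ are conjugate, so they have the same set of regular radii. We choose $\rho_1$ and $\rho_3$ by a rule that depends only on this set, and $\rho_4$ by a rule that depends only on the system for $J_4$. Let $C_i(y)=B^y_{J_i}(\rho_i)y$ and $P_i(y)=\mu_{C_i(y)}(A)$.

By Lemma~\ref{lem:constant}, if $y'\in C_i(y)$ then $y\in C_i(y')$ and $|C_i(y')|=|C_i(y)|$. Thus the kernel $\mu_{C_i(y)}(y')$ is symmetric and stochastic. Moreover $C_i(y)\subseteq B_\kappa y$. Therefore
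\[\sum_{y\in Bg}P_i(y)\geq|A\cap B_{1-\kappa}g|\geq0.999\alpha_0|B|,\]
and we can fix $y\in Bg$ with $P_1(y)+\dots+P_4(y)\geq3.996\alpha_0$. If some $P_i(y)$ is at least $1.001\alpha_0$, then (ii) holds with $B'=B^y_{J_i}(\rho_i)$ and $g'=y$. So we may assume that $P_i(y)\geq0.993\alpha_0$ for all $i$.

For $i=1,2,3$ the set
\[Z_i=\{y^{a_i}h^{\delta_i}y^{-a_i}:hy\in A\cap C_i(y)\}\]
has density $P_i(y)$ in $B^y_I(\rho_i)$. Fix $t\in B^y_I(\rho_0)$ and $x_4,\dots,x_k\in A\cap C_4(y)$. Since $I\subseteq I'+e_j$, each factor of~\eqref{eq:word} that comes from these variables lies in $B^y_I(\rho_4)$. The equation $w=t$ becomes $t_0z_1t_1z_2t_2z_3t_3=t$ with $z_i\in Z_i$, that is
\[(z_1t_1)(z_2t_2)=t'z_3^{-1},\qquad t'=t_0^{-1}tt_3^{-1},\]
where $t_1,t_2,t'\in B^y_I(n\rho_4)$. Define
\[A_1=Z_1t_1\cap B^y_I(\rho_1),\qquad A_2=Z_2t_2\cap B^y_I(\rho_1),\qquad A_3=t'Z_3^{-1}\cap B^y_I(\rho_3).\]
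We have $\rho_4\leq\kappa\rho_3$ and $\rho_3\leq\kappa\rho_1$. By~\eqref{eq:shift} the three sets have densities at least $0.992\alpha_0$ in their Bohr sets, and Lemma~\ref{lem:km} applies with $\alpha/2$ in place of $\alpha$.

If its first conclusion holds for all choices of $t,x_4,\dots,x_k$, we sum over $x_4,\dots,x_k$ and obtain (i). Otherwise, for some $i\in\{1,2\}$, the set $Z_i$ has density at least
\[1.01\cdot0.992\alpha_0\geq1.001\alpha_0\]
in $B^*h$, where $h\in H^y_I$ and $B^*$ is a refinement of $B^y_I(\rho_3)$ of cost $L^8$. We take inverses if $\delta_i=-1$, apply the map $z\mapsto y^{-a_i}zy^{a_i}$, and multiply by $y$ on the right. This gives (ii) with $J=J_i$.
\end{proof}

It remains to add up the costs.

\begin{proof}[Proof of Theorems~\ref{thm:count} and~\ref{thm:bohr}]
We start with $H=G$, $\Gamma=\{0\}$, $\rho=1$ and $g=1$, which has type $(0,0;1,0)$, and apply Lemma~\ref{lem:iterate} repeatedly. A density is at most $1$, so case (i) occurs after at most $CL$ steps. We estimate the ranks, the radii and the indices, in this order.

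By~\eqref{eq:cost} each step has $r\leq CL^8$, whatever the other parameters are. By Lemma~\ref{lem:type} we always have
\[r_1\leq CL^9,\qquad r_0\leq C_wL^{10},\]
so the same $d=\lceil C_wL^{10}\rceil$ can be used in all steps. Each step then multiplies the radius by at least $\exp(-C_wL^8\log L)$, and all radii that occur are at least
\[\exp(-C_wL^9\log L).\]
Using~\eqref{eq:cost} once more, each step has
\[s\leq C_wL^8(L^{10}\cdot L^9\log L)^3=C_wL^{65}\log^3L.\]
By Lemma~\ref{lem:type} we always have $s_1\leq C_wL^{66}\log^3L$ and $s_0\leq C_wL^{67}\log^3L$.

In the last step, therefore, both $H^y_I$ and $H^y_{I'}$ have index at most $\exp(C_wL^{68})$, and Proposition~\ref{prop:bohr} gives
\[|B^y_{I'}(\rho_0)|\geq\rho_0^d|H^y_{I'}|\geq\exp(-C_wL^{68})|G|.\]
Case (i) now proves Theorem~\ref{thm:bohr} with $B=B^y_I(\rho_0)$. Theorem~\ref{thm:count} is the case $t=1$.
\end{proof}

\section{Applications}
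The count gives a bound on the size of solution-free sets that is uniform over all finite groups.

\begin{corollary}
Let $w$ be as in Theorem~\ref{thm:count}. If $A\subseteq G$ contains no solution to $w=1$ with pairwise distinct entries, then
\[|A|\leq C_w\exp(-c_w\log^{1/68}|G|)|G|.\]
\end{corollary}
\begin{proof}
For $i\neq j$ there are at most $|G|^{k-2}$ solutions with $x_i=x_j$, because some simple variable is neither $x_i$ nor $x_j$ and is determined by the others. Theorem~\ref{thm:count} gives $\exp(-C_w\log^{68}(2/\alpha))\leq k^2/|G|$, and we rearrange.
\end{proof}

It also shows that almost every power of an element of $A$ is a popular product.

\begin{corollary}
Let $m\geq3$, $0<\epsilon\leq1$ and $A\subseteq G$. For all but at most $\epsilon|G|$ elements $a\in A$, the power $a^m$ has at least $\delta|G|^{m-1}$ representations as a product of $m$ elements of $A$, where $\delta=\exp(-C_m\log^{68}(2/\epsilon))$.
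\end{corollary}
\begin{proof}
The set of exceptional elements contains fewer than $\delta|G|^m$ solutions to $x_1\cdots x_m=y^m$. By Theorem~\ref{thm:count} its density is less than $\epsilon$.
\end{proof}

\end{document}
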